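\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\la}{\lambda}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\dU}{\dot U}
\newcommand{\dB}{\dot B}
\newcommand{\bB}{\mathbf B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\FF}{\mathscr F}
\newcommand{\LL}{\mathscr L}
\newcommand{\nn}{\mathsf n}
\newcommand{\ba}{\mathbf a}
\newcommand{\sP}{\mathsf P}
\newcommand{\sS}{\mathsf S}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\val}{val}
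\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title[Extremal weight modules of Kac--Moody type]{Extremal weight modules of Kac--Moody type, Kashiwara's conjecture, and the lattice Fock space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study extremal weight modules over the quantized enveloping algebra of an arbitrary symmetrizable Kac--Moody algebra. Kashiwara conjectured that their natural bilinear form is nondegenerate and makes the global basis almost orthonormal. We show that this fails in every indefinite type, and that it holds in all types after dividing by the radical, which is spanned by global basis elements. The radical is the first step of a canonical filtration, defined also on the tensor product of a highest and a lowest weight module, whose layers all have almost orthonormal global bases. In symmetric type we compute this filtration by vertex operators: the position of a global basis element is given by the lowest energy at which it acts nontrivially on a lattice Fock space.
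\end{abstract}
\maketitle

\section{Introduction}

\subsection{Extremal weight modules}
Let $\g$ be a symmetrizable Kac--Moody algebra. To each integral weight $\la$, Kashiwara \cite{K94} attached an integrable $U_q(\g)$-module $V(\la)$ with a global basis, generated by an extremal vector $u_\la$. It is irreducible of highest or lowest weight when $\pm\la$ lies in the Tits cone. The remaining modules are well understood in affine type \cite{K02,N,BN} and in type $A_{+\infty}$. In the latter case, Kwon and Lee \cite{KwL} determined the socle filtration of $V(\xi)\otimes V(-\zeta)$ for dominant $\xi$ and $\zeta$, and its layers are sums of extremal weight modules.

Much less is known in indefinite type. The crystal of $V(\la)$ has been studied in rank two \cite{SY,H}. Recently Lee \cite{Lee} categorified $V(\la)$ for every $\g$ by means of orthodox bases, and obtained from this a symmetric bilinear form on $V(\la)$.

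\subsection{Kashiwara's conjecture}
Put $\nn(\la)=(\la,\la)/2$. The module $V(\la)$ has a unique symmetric bilinear form such that distinct weight spaces are orthogonal, $e_i$ is adjoint to $f_i$, and $\langle u_\la,x\rangle=\delta_{x,u_\la}$ for every global basis element $x$. Kashiwara \cite[end of \S2]{K05} conjectured the following for every symmetrizable $\g$:
\begin{itemize}
\item[(K1)] the form is nondegenerate;
\item[(K2)] $\langle x,y\rangle\in q^{\nn(\mu)-\nn(\la)}(\delta_{xy}+qA_0)$ for global basis elements $x,y$ of weight $\mu$;
\item[(K3)] the global basis elements of weight $\la$ are orthonormal.
\end{itemize}
Here $A_0\subset\Q(q)$ is the local ring at $q=0$. (The exponent in (K2) is printed in \cite{K05} without the factor $1/2$, which is already needed for $\mathfrak{sl}_2$.) The affine case is a theorem of Nakajima \cite{N} and Beck--Nakajima \cite{BN}.

The main result of this paper settles the conjecture. For every $\g$ and $\la$, we prove that the radical of the form is spanned by global basis elements, and that the quotient $V^{\min}(\la)$ by the radical satisfies (K1)--(K3) (Theorem \ref{thm:main}). We also show that in every indefinite type the radical is nonzero for some $\la$ (Theorem \ref{thm:fail}). So for indecomposable $\g$, the conjecture as stated is true exactly in finite and affine type.

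\subsection{A filtration on tensor products}
Let $\dB$ be the canonical basis of the modified algebra $\dU$. The global bases of $V(\la)$ and of $V(\xi)\otimes V(-\zeta)$, where $\xi-\zeta=\la$, are subsets of $\dB1_\la$. We define a function $\ba$ on $\dB$ such that, for $M$ either of these modules, the elements $x$ with $\ba(x)\ge\nn(\la)+k$ span a submodule $M^k$, and
\begin{equation}\label{eq:intro1}
M=M^0\supset M^1\supset\cdots,\qquad \bigcap_kM^k=0,\qquad M^k/M^{k+1}\cong\bigoplus_dV_d.
\end{equation}
Each $V_d$ is an integrable module with a global basis and a nondegenerate form satisfying the analogue of (K2). The top layer is $V^{\min}(\la)$ (Theorem \ref{thm:filt}). This gives a counterpart, for arbitrary $\g$, of the filtration by extremal weight modules in \cite{KwL}, although it is not a socle filtration in general.

\subsection{The lattice Fock space}
Suppose that $\g$ is symmetric. Then $\g$ acts by the vertex operators of Frenkel--Kac \cite{FK} (see also \cite{Bo}) on a Fock space $\FF=\bigoplus_\la\C[p_{i,n}]e^\la$, preserving each energy space $\FF_a$. We may add vertices to the Dynkin diagram to make the Cartan matrix invertible. We then prove that
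\begin{equation}\label{eq:intro2}
\ba(x)=\min\{\,a\mid x\FF_a\ne0\,\}\qquad(x\in\dB),
\end{equation}
where $x$ is specialized at $q=1$, and that $x$ has rank one on $\FF_{\ba(x)}$ (Theorem \ref{thm:fock}). In particular, for $x\in\dB1_\la$,
\[
xu_\la\ \text{lies in the radical}\iff xe^\la=0 .
\]
The right-hand side is an explicit iterated residue. Up to normalization, $\ba$ is the $a$-function of Lusztig \cite{L95}. Thus \eqref{eq:intro2} is analogous to the fact that a special representation of a Weyl group first occurs in the symmetric algebra in degree $a$, where it is spanned by Goldie rank polynomials \cite{J}. For nonsymmetric $\g$, the function $\ba$ is computed in the unfolded algebra (Proposition \ref{prop:general}).

\subsection{Simple quotients and the hard Lefschetz theorem}
The proof in affine type embeds $V(\la)$ into a tensor product of level zero fundamental modules, and no such modules are available in general. We work instead with the quotient of the Kac--Moody $2$-category by its largest proper left ideal. In this quotient any finite set of objects comes from a quiver Hecke algebra after an extremal reflection. This lets us apply the geometry of quiver representations, and in particular the relative hard Lefschetz theorem.

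Several ideas are borrowed. The elements $d$ in \eqref{eq:intro1} are modelled on Lusztig's distinguished involutions \cite{L87} and on their categorical form due to Mazorchuk--Miemietz \cite{MM}. The relative hard Lefschetz theorem was applied to cells of Hecke algebras by Elias--Williamson \cite{EW}. Enlargements of the Dynkin diagram were used by Fang--He \cite{FH1,FH2} to prove the positivity of $\dB$ in symmetric type. The folding procedure is Lusztig's \cite{L93}, and was adapted to quiver Hecke algebras by McNamara \cite{Mc}.

\subsection{The organization}
Section \ref{sec:pre} collects the results that we use. In Section \ref{sec:simple} we study the simple quotients, and in Section \ref{sec:a} we construct $\ba$ in symmetric type. In Section \ref{sec:fock} we prove \eqref{eq:intro2}. Section \ref{sec:fold} passes to symmetrizable type, and Section \ref{sec:main} contains the results on extremal weight modules and tensor products.

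\section{Preliminary}\label{sec:pre}

\subsection{Modified quantized enveloping algebras}
Let $A=(a_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix, with $I$ finite. Let $P$ be a weight lattice containing linearly independent simple roots $\alpha_i$ and fundamental weights $\Lambda_i$. Let $Q$ be the root lattice and $W$ the Weyl group. We fix an invariant symmetric form on $P$ with $(\alpha_i,\alpha_i)\in2\Z_{>0}$, and call $\g$ \emph{symmetric} if $(\alpha_i,\alpha_i)=2$ for all $i$. Write $\la_i=\langle h_i,\la\rangle$ and $q_i=q^{(\alpha_i,\alpha_i)/2}$. We have $\nn(\la+Q)\subset\nn(\la)+\Z$ and
\begin{equation}\label{eq:norm}
\nn(\la\pm\alpha_i)>\nn(\la)\quad\text{if }\pm\la_i\ge0 .
\end{equation}

Let $\dU=\bigoplus1_\mu\dU1_\la$ be the modified algebra, with integral form $\dU_\Z$ and canonical basis $\dB$ \cite{L93,K94}. Let $\bB$ be the canonical basis of Lusztig's algebra $\mathbf f$. Then $b^\pm1_\la\in\dB$ for $b\in\bB$. Every element of $\dB$ has a unique label $b\diamond_\la b'$, and it occurs with coefficient $1$ in $b^+b'^-1_\la$ \cite[25.2]{L93}. Write
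\[
xy=\sum_zm_{x,y}^z\,z\qquad(x,y,z\in\dB).
\]
The coefficients are bar-invariant Laurent polynomials. Hence $\val m^z_{x,y}=-\deg m^z_{x,y}$, where $\val$ is the order at $q=0$. We put $\val0=\infty$ and $\deg0=-\infty$.

Let $\sharp$ be the $\Q(q)$-linear anti-involution which fixes each $1_\la$ and exchanges $e_i$ and $f_i$. It permutes $\dB$ \cite[4.3]{K94}. By \cite[26.1]{L93}, $\dU$ has a unique symmetric bilinear form for which the spaces $1_\mu\dU1_\la$ are orthogonal, $(b^-1_\la,b'^-1_\la)$ is Lusztig's form on $\mathbf f$ with $v=q^{-1}$, and
\begin{equation}\label{eq:adj}
(ux,y)=q^{\nn(\nu)-\nn(\mu)}(x,u^\sharp y)\qquad(u\in1_\mu\dU1_\nu).
\end{equation}
By \cite[26.3.1]{L93}, we have $(x,y)\in\delta_{xy}+q\Z[[q]]$ for $x,y\in\dB$, and
\begin{equation}\label{eq:signed}
\pm\dB=\{\,x\in\dU_\Z\mid\overline x=x,\ (x,x)\in1+qA_0\,\}.
\end{equation}
For $w\in1_\la\dB1_\la$ put $\Delta(w)=\nn(\la)+\val(1_\la,w)$. By \eqref{eq:adj}, we have $\Delta(w^\sharp)=\Delta(w)$ and
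\begin{equation}\label{eq:expand}
(x,y)=\sum_wq^{\nn(\la)-\nn(\mu)}\,m^w_{x^\sharp,y}\,(1_\la,w)\qquad(x,y\in1_\mu\dB1_\la).
\end{equation}
The term indexed by $w$ has order $\Delta(w)-\nn(\mu)-\deg m^w_{x^\sharp,y}$.

\subsection{Based quotients}
A \emph{based quotient} $M$ of $\dU1_\la$ is a quotient by a submodule spanned by a subset of $\dB$. We denote by $B(M)\subset\dB1_\la$ the remaining basis, and by $\LL(M)$ its $A_0$-span.

For dominant $\xi,\zeta$ with $\xi-\zeta=\la$, the module $V(\xi)\otimes V(-\zeta)$ is a based quotient. Any vector of weight $\la$ in an integrable module is the image of $u_\xi\otimes u_{-\zeta}$ under a homomorphism, if $\xi$ is large \cite[23.3.10]{L93}. So for an integrable based quotient $M$, the set $B(M)$ is a lower global basis with crystal lattice $\LL(M)$, and we identify it with its crystal. By \cite[\S5]{K93},
\begin{equation}\label{eq:string}
f_i^{(n)}z\in\genfrac{[}{]}{0pt}{}{\varepsilon_i(z)+n}{n}_i\tilde f_i^nz+\sum_{\varepsilon_i(z')>\varepsilon_i(z)+n}\Q(q)z'\qquad(z\in B(M)),
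\end{equation}
and similarly for $e_i$ and $\varphi_i$. We call a module \emph{bounded} if $\nn$ is bounded above on its weights. A bounded module is integrable.

A weight vector $u$ in an integrable module is \emph{extremal} if it belongs to a set of nonzero weight vectors with the following property. For each member $u'$, of weight $\mu$, the set contains $S_iu'=f_i^{(\mu_i)}u'$ and $e_iu'=0$ if $\mu_i\ge0$, and it contains $S_iu'=e_i^{(-\mu_i)}u'$ and $f_iu'=0$ if $\mu_i\le0$. Extremal elements of a crystal are defined in the same way. The module $V(\la)$ is universal among modules generated by an extremal vector $u_\la$ of weight $\la$. It is a based quotient of $\dU1_\la$, and $u_{w\la}\mapsto S_wu_\la$ defines an isomorphism $V(w\la)\to V(\la)$ which preserves the global bases (\cite[\S8]{K94}, \cite[\S2]{K05}).

\begin{lem}[cf.\ {\cite[\S3]{K02}}]\label{lem:dem}
Every finite set of global basis elements of $V(\la)$ is contained in $\{\,b^-S_wu_\la\mid b\in\bB\,\}$ for some $w\in W$. The same holds with $b^+$ in place of $b^-$.
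\end{lem}
\begin{proof}
Let $u=S_wu_\la$ have weight $\mu$, and put $N=U_q^-(\g)u$. If $\mu_i\ge0$, then $e_iN\subset N$. If $\mu_i<0$, then $N\subset N'=U_q^-(\g)S_iu$ and $e_iN'\subset N'$. By induction, every finite subset of $V(\la)$ lies in some $U_q^-(\g)S_wu_\la$. This space is spanned by the vectors $b^-S_wu_\la$, each of which is zero or a global basis element. The case of $b^+$ is symmetric.
\end{proof}

\begin{lem}\label{lem:reduce}
Let $M$ be a bounded based quotient, and let $m\in M_\mu$. If $b^-m\in\LL(M)$ for all $b\in\bB$, then $xm\in\LL(M)$ for all $x\in\dB$.
\end{lem}
\begin{proof}
\emph{Step 1.} We first show that the coefficient in $xm$ of an extremal element $z\in B(M)$ lies in $A_0$. Let $\dU$ act on $M^\vee=\bigoplus_\nu M_\nu^*$ through $\sharp$. This module is bounded. Let $z^*\in M^\vee$ be the coordinate function of $z$, and let $\nu$ be its weight.

By \eqref{eq:string} and its analogue, $\tilde e_iz=0$ implies $e_iz^*=0$ and $f_i^{(\nu_i)}z^*=(\tilde f_i^{\nu_i}z)^*$. The same holds with $e$ and $f$ exchanged. So $z^*$ is extremal and $S_wz^*=(S_wz)^*$, and there is a homomorphism $V(\nu)\to M^\vee$ sending $u_\nu$ to $z^*$. By Lemma \ref{lem:dem}, $x^\sharp u_\nu$ is zero or equals $(b^-)^\sharp S_wu_\nu$ for some $b$ and $w$. Hence $z^*(xm)=(x^\sharp z^*)(m)$ is zero or equals $(S_wz)^*(b^-m)\in A_0$.

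\emph{Step 2.} Choose $T=V(\xi)\otimes V(-\zeta)$ and $R:T\to M$ with $R(u_\xi\otimes u_{-\zeta})=m$. We must show that $R(\LL(T))\subset\LL(M)$. If this fails, take a weight $\nu$ at which it fails, with $\nn(\nu)$ maximal. Choose $t\in\LL(T)_\nu$ and $k>0$ such that $m'=q^kR(t)$ lies in $\LL(M)\setminus q\LL(M)$.

By Step 1, some non-extremal $z$ occurs in $m'$ modulo $q$. By \eqref{eq:norm}, there is a product $\Psi$ of crystal operators such that $\Psi z\neq0$ has a weight $\nu'$ with $\nn(\nu')>\nn(\nu)$. Since $\Psi$ is injective on the crystal elements that it does not kill, $\Psi m'\notin q\LL(M)$. But $\Psi m'=q^kR(\Psi t)\in q\LL(M)$ by the choice of $\nu$, a contradiction.
\end{proof}

\subsection{The Kac--Moody $2$-category}
From here to the end of Section \ref{sec:fock}, we assume that $\g$ is symmetric. Orient the Dynkin graph, with $n_{ij}$ arrows from $i$ to $j$. Choose signs $c_{i,\la}$ such that $c_{i,\la+\alpha_j}=(-1)^{n_{ij}}c_{i,\la}$. Let $\cU$ be the Kac--Moody $2$-category of Khovanov--Lauda and Rouquier over $\C$, in the cyclic form of \cite{BHLW}, with polynomials $(-1)^{n_{ij}}(u-v)^{-a_{ij}}$ and bubble parameters $c_{i,\la}$. We adjoin direct sums, summands and grading shifts $q^k$.

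We refer to the $1$-morphisms as objects. They are generated by $E_i1_\la$ and $F_i1_\la$. Horizontal composition is written by juxtaposition and vertical composition by $\circ$. The spaces $\Hom$ are graded, and morphisms are homogeneous of arbitrary degree. We use the following known facts.

\smallskip
(U1) \cite{KhL3,BHLW} The $2$-category $\cU$ is pivotal. An object $X\in1_\mu\cU1_\la$ has a two-sided adjoint $X^\sharp$ up to shift. The maps $\coev:1_\la\to X^\sharp X$ and $\ev:X^\sharp X\to1_\la$ have degree $\nn(\mu)-\nn(\la)$, and
\[
\Hom(XY,Z)\cong q^{\nn(\la)-\nn(\mu)}\Hom(Y,X^\sharp Z),\qquad
\Hom(Z,XY)\cong q^{\nn(\la)-\nn(\mu)}\Hom(X^\sharp Z,Y).
\]

(U2) \cite{KhL3,W16} The algebra $\Pi_\la=\End(1_\la)$ is a polynomial ring on generators $p_{i,n}$ of degree $2n$, for $i\in I$ and $n\ge1$. The morphisms between two words in the $E_i$ and $F_i$ form a free $\Pi_\la$-module, with a basis of dotted reduced diagrams. The Krull--Schmidt property holds, and the split Grothendieck ring is $\dU_\Z$. Moreover $[X^\sharp]=\overline{[X]}{}^\sharp$, and $\Hom(X,Y)$ has graded rank $(\overline{[X]},[Y])$ over $\Pi_\la$.

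\smallskip
(U3) \cite{KhL3,BHLW} The generators can be chosen as follows. An $i$-coloured circle with $r$ dots, with weight $\la$ outside and $\la\mp\alpha_i$ inside, equals $c_{i,\la}$ times the coefficient of $z^{r+1\mp\la_i}$ in $\exp(\pm\sum_np_{i,n}z^n/n)$. Across a $j$-coloured strand with dot $\mathsf y$, the bubble slide relations read
\begin{equation}\label{eq:slide}
p_{i,n}|_{\la+\alpha_j}=p_{i,n}|_\la+a_{ij}\,\mathsf y^n .
\end{equation}

(U4) \cite{VV,R} For $b\in\bB$ there is a summand $\sP_b$ of a shifted word in the $F_i$, with class $b^-$, such that $\dim_q\Hom(\sP_b1_\la,\sP_{b'}1_\la)\in\delta_{bb'}+q\Z[[q]]$. The same holds for $b^+$. Let $\theta\in\End(\sP_b)$ be the sum of the dots on all strands. If $b''$ occurs in $bb'$ with a coefficient of degree $k$, then there are $g:\sP_{b''}\to\sP_b\sP_{b'}$ and $h:\sP_b\sP_{b'}\to\sP_{b''}$ of degree $-k$ with
\begin{equation}\label{eq:HL}
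h\circ(\theta^k\sP_{b'})\circ g=\id .
\end{equation}
The last assertion is the relative hard Lefschetz theorem \cite[6.2.10]{BBD}. Indeed, the monoidal equivalence of \cite{VV,R} with Lusztig's category of complexes takes $\sP_b\sP_{b'}$ to the direct image of a simple perverse sheaf of geometric origin under a projective map. The fibres of this map lie in a product of Grassmannians, and $\theta$ acts up to sign as the first Chern class of the Pl\"ucker line bundle.

\section{Simple quotients of the $2$-category}\label{sec:simple}

\subsection{The categories $\cM_z$}
A \emph{left ideal} of $\cU1_\la$ is a homogeneous ideal of this category which is stable under $f\mapsto Xf$ for all objects $X$. Let $z\in\cU1_\la$ be indecomposable. Since its degree zero endomorphisms form a local ring, there is a largest left ideal not containing $\id_z$. Let $\cM_z$ be the quotient by this ideal. Thus $f$ is nonzero in $\cM_z$ if and only if $h\circ Xf\circ g=\id_z$ for some $X$, $g$ and $h$.

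The $2$-category $\cU$ acts on $\cM_z$, and the isomorphisms in (U1) hold for $Y,Z\in\cM_z$. The indecomposable objects which do not vanish in $\cM_z$ remain indecomposable and pairwise non-isomorphic. We write $\cM_\la$ when $z=1_\la$.

We say that $z$ \emph{splits} a morphism $f:1_\la\to X$ if $zf:z\to zX$ has a left inverse.

\begin{lem}\label{lem:split}
A morphism $f:1_\la\to X$ is nonzero in $\cM_z$ if and only if $z$ splits $f$. In particular, $\dim_q\Hom_{\cM_\la}(1_\la,X)$ is the graded multiplicity of $1_\la$ as a summand of $X$.
\end{lem}
\begin{proof}
For $g:z\to Y$ and $h:YX\to z$, we have $h\circ Yf\circ g=h\circ gX\circ zf$. This gives the first assertion. For $z=1_\la$ and $X$ indecomposable, it says that $f$ survives exactly when it is an isomorphism.
\end{proof}

Let $\kappa$ be the natural map from $\dU1_\la$ onto the split Grothendieck group of $\cM_\la$, with scalars extended to $\Q(q)$.

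\begin{prop}\label{prop:ext}
Let $\Omega\subset\dB1_\la$ be finite. There is an object $\sS$ of some weight $\la'$ such that $X\mapsto X\sS$ is an equivalence $\cM_{\la'}\to\cM_\la$, and each $\kappa(x)$ with $x\in\Omega$ is zero or of the form $[\sP_b\sS]$. In particular, $\kappa(x)$ is zero or the class of an indecomposable object.
\end{prop}
\begin{proof}
Suppose that $n=\la_i\ge0$. By (U1) and (U2), morphisms between $1_\la$ and $F_iE_i1_\la$ have degree at least $n+1$ in both directions. So no shift of $1_\la$ is a summand of $F_iE_i1_\la$. By adjunction and Lemma \ref{lem:split}, $E_i1_\la=0$ in $\cM_\la$. Similarly $F_i1_{s_i\la}=0$ in $\cM_{s_i\la}$.

Let $\mathcal N$ and $\mathcal N'$ be the quotients of $\cU1_\la$ and $\cU1_{s_i\la}$ by the left ideals generated by the identities of these two objects. In $\dU$ we have
\[
f_i^{(n+2)}e_i1_\la=e_if_i^{(n+2)}1_\la+f_i^{(n+1)}1_\la,\qquad
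e_i^{(n)}f_i^{(n)}1_\la=\sum_{t=0}^n\genfrac{[}{]}{0pt}{}{n}{t}f_i^{(t)}e_i^{(t)}1_\la .
\]
By (U2) these identities lift to isomorphisms. Hence $F_i^{(n+1)}1_\la=0$ and $E_i^{(n)}F_i^{(n)}1_\la\cong1_\la$ in $\mathcal N$, and the symmetric statements hold in $\mathcal N'$. It follows that $X\mapsto XF_i^{(n)}$ and $X\mapsto XE_i^{(n)}$ are quasi-inverse equivalences between $\mathcal N'$ and $\mathcal N$. They commute with the action of $\cU$, so they match the largest proper left ideals. Thus they induce equivalences between $\cM_{s_i\la}$ and $\cM_\la$.

By iteration, $\kappa(1_\la)$ is an extremal vector, so $\kappa$ factors through $V(\la)$. Moreover, the image of each $S_wu_\la$ is the class of an object $\sS$ which gives an equivalence $\cM_{w\la}\to\cM_\la$. Now apply Lemma \ref{lem:dem} and (U4).
\end{proof}

\subsection{Enlarging the Dynkin diagram}
Many objects vanish in $\cM_\la$. We show that each of them can be seen in such a quotient for a larger algebra.

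\begin{lem}\label{lem:closed}
For a nonzero $X\in1_\mu\cU1_\la$, some nonzero element of $\Pi_\la$ factors through $X^\sharp X$.
\end{lem}
\begin{proof}
By the commutation relations, $X^\sharp X$ is a summand of a sum of shifts of objects $F_{\mathbf i}^\sharp F_{\mathbf j}1_\la$, where $F_{\mathbf i}$ and $F_{\mathbf j}$ are words in the $F_i$. Since $\coev\ne0$, it suffices to prove that every nonzero $f:1_\la\to F_{\mathbf i}^\sharp F_{\mathbf j}1_\la$ has a nonzero composite $h\circ f\in\Pi_\la$.

Let $R=\End(\bigoplus F_{\mathbf k}1_\la)$, where $\mathbf k$ runs over the words with the same weight as $\mathbf j$, and let $l$ be their length. Let $\tr:R\to\Pi_\la$ be the trace given by closing all strands on the left. If $f$ corresponds to $r\in R$ by adjunction, then the composites $h\circ f$ are the elements $\tr(r'r)$ with $r'\in R$. So we must show that $\tr$ does not vanish on a nonzero two-sided ideal of $R$.

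By (U2), $R$ is the tensor product of a quiver Hecke algebra with $\Pi_\la$. It is free of rank $(l!)^2$ over its centre, and it acts faithfully on a module of rank $l!$ \cite{KhL1,R}. So it becomes a matrix algebra over the fraction field of its centre. Every nonzero ideal therefore meets the centre. In particular, it contains a nonzero element $c\in\Pi_\la[\mathsf y_1,\dots,\mathsf y_l]\subset\End(F_{\mathbf j}1_\la)$.

Write $c=\sum_{k\le K}c_k\mathsf y^k$ with $c_K\ne0$, where $\mathsf y$ is the dot on the leftmost strand. By \eqref{eq:slide}, we may regard the $c_k$ as polynomials in the other dots and in the $p_{i,n}$ placed just to the right of that strand. Closing the leftmost strand of $c\,\mathsf y^N$ gives $\sum_kc_k\beta_{k+N}$, where $\beta_r$ is a circle with $r$ dots. By (U3), for large $N$ the element $\beta_{K+N}$ involves a generator $p_{i,n}$ that occurs nowhere else in this sum. So the sum is nonzero. By induction on $l$, we obtain $\tr(cr')\ne0$ for some monomial $r'$ in the dots.
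\end{proof}

For $N\ge1$, let $\tilde\g$ be obtained from $\g$ by attaching $N$ new vertices to each $i\in I$, each by a single edge. Let $J$ be the set of new vertices. Choose a weight $\tilde\la$ with $\tilde\la_i=\la_i+N$ for $i\in I$ and $\tilde\la_j=-N$ for $j\in J$, and put
\[
v=\prod_{j\in J}E_j1_{\tilde\la}.
\]
The weight on the left of $v$ agrees with $\la$ on $I$, and we denote it again by $\la$. With compatible signs $c_{i,\la}$, we obtain a functor $X\mapsto Xv$ from $\cU1_\la$ to $\tilde\cU1_{\tilde\la}$. By (U2) and \eqref{eq:slide}, horizontal composition gives
\begin{equation}\label{eq:tensorC}
\Hom(Xv,Yv)=\Hom(X,Y)\otimes C,\qquad C=\C[\,\mathsf y_j,\ p_{j,n}\mid j\in J,\ n\ge1\,].
\end{equation}
Here $C$ is generated in positive degrees. So the functor preserves indecomposability and reflects isomorphism.

\begin{lem}\label{lem:detect}
Let $X\in\cU1_\la$ be nonzero. Then $Xv\ne0$ in $\tilde\cM_{\tilde\la}$ for all large $N$.
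\end{lem}
\begin{proof}
In $\tilde\cM_{\tilde\la}$ we have $F_j1_{\tilde\la}=0$ for $j\in J$, so $[v^\sharp v]=[N]^{|J|}[1_{\tilde\la}]$. Hence the endomorphism algebra of $v$ in this category has graded dimension $(1+q^2+\dots+q^{2N-2})^{|J|}$. It is generated by the dots $\mathsf y_j$, so these satisfy no relation of degree less than $2N$.

By \eqref{eq:slide}, $p_{i,n}\in\Pi_\la$ acts on $v$ as $-\sum_j\mathsf y_j^n$, where $j$ runs over the $N$ vertices attached to $i$. Therefore $pv\ne0$ for every nonzero $p\in\Pi_\la$ of degree less than $2N$. Take $p$ as in Lemma \ref{lem:closed}. Then $X^\sharp Xv\ne0$ for large $N$.
\end{proof}

\subsection{The hard Lefschetz theorem in $\cU$}
We need the following auxiliary statement. In finite type it is due to Webster \cite{W15}, and the positivity of $m^z_{x,y}$ which it implies is proved in \cite{FH2}.

\begin{lem}\label{lem:mixed}
Every $x\in\dB$ is the class of an indecomposable object.
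\end{lem}
\begin{proof}
Write $x=\sum_Xc_X[X]$, where the $X$ are indecomposable and distinct up to shift, and $c_X\neq0$. Choose $N$ so that all the $Xv$ are nonzero in $\tilde\cM_{\tilde\la}$. They are then indecomposable and distinct up to shift there. By \eqref{eq:tensorC}, we have $(xv,xv)=(1-q^2)^{-|J|}(x,x)$. So $\pm xv$ is a canonical basis element for $\tilde\g$ by \eqref{eq:signed}.

By Proposition \ref{prop:ext}, $\sum_Xc_X[Xv]$ is, up to sign, the class of one indecomposable object. Hence $x=\pm q^k[X]$ for a single $X$. The sign is $+$, because $x$ occurs with coefficient $1$ in some $b^+b'^-1_\la$, which is the class of an object.
\end{proof}

From now on, $x\in\dB$ also denotes this object. Every indecomposable object is a shift of one of these, and $m^z_{x,y}$ is the graded multiplicity of $z$ in $xy$. By (U2),
\begin{equation}\label{eq:positive}
\dim_q\Hom(x,y)=\dim_q\Hom(y,x)\in\delta_{xy}+q\Z_{\ge0}[[q]]\qquad(x,y\in\dB).
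\end{equation}

\begin{prop}\label{prop:HL}
Let $x=b^-1_\mu$ with $b\in\bB$, and let $y,z\in\dB1_\la$. If $m^z_{x,y}$ is nonzero of degree $k$, then there are $g:z\to xy$ and $h:xy\to z$ of degree $-k$ with $h\circ(\theta^ky)\circ g=\id_z$.
\end{prop}
\begin{proof}
Choose $N$ so that $yv$ and $zv$ are nonzero in $\tilde\cM_{\tilde\la}$. By Proposition \ref{prop:ext}, they are isomorphic there to $\sP_{b'}\sS$ and $\sP_{b''}\sS$, with the same $\sS$. The graded multiplicity of $zv$ in $xyv\cong\sP_b\sP_{b'}\sS$ equals both $m^z_{x,y}$ and the coefficient of $b''$ in $bb'$.

So \eqref{eq:HL} gives $g$ and $h$ of degree $-k$ with $h\circ(\theta^kyv)\circ g=\id_{zv}$ in $\tilde\cM_{\tilde\la}$. Lift them to $\tilde\cU$. The equality persists, since the degree zero endomorphisms of $zv$ are scalars. Finally, set the generators of $C$ in \eqref{eq:tensorC} equal to zero.
\end{proof}

\section{The function $\ba$}\label{sec:a}

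\subsection{Distinguished elements}

\begin{lem}\label{lem:d}
Let $x,y\in1_\mu\dB1_\la$ and $w\in1_\la\dB1_\la$. Then
\[
\nn(\mu)+\deg m^w_{x^\sharp,y}\le\Delta(w).
\]
For given $y$, equality holds for exactly one pair $(x,w)$, which has the form $(y,d)$. We have $d^\sharp=d$, and the lowest degree part of $\Hom(1_\la,d)$ is spanned by a single morphism $\epsilon_d$. Moreover, $\coev=\iota_y\circ\epsilon_d$ for a split monomorphism $\iota_y:d\to y^\sharp y$.
\end{lem}
\begin{proof}
By adjunction, $q^{\nn(\mu)-\nn(\la)}\Hom(x,y)$ is the direct sum of the spaces $\Hom(1_\la,w)$ with graded multiplicities $m^w_{x^\sharp,y}$. The lowest degree of $\Hom(1_\la,w)$ is $\Delta(w)-\nn(\la)$. By \eqref{eq:positive}, the inequality holds, and it is strict if $x\ne y$. If $x=y$, the lowest degree part of $\Hom(1_\la,y^\sharp y)$ is spanned by $\coev$, so it comes from exactly one summand of $y^\sharp y$. This gives $d$, $\epsilon_d$ and $\iota_y$. The uniqueness of $d$ implies $d^\sharp=d$.
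\end{proof}

We denote this element by $d_y$, and define
\begin{equation}\label{eq:defa}
\ba(y)=\Delta(d_y)=\nn(\mu)+\deg m^{d_y}_{y^\sharp,y}.
\end{equation}
Thus $\deg\epsilon_{d_y}=\ba(y)-\nn(\la)$ and $\deg\iota_y=\nn(\mu)-\ba(y)$. Write $z\le y$ if $m^z_{x,y}\ne0$ for some $x\in\dB$. This is a preorder, and its equivalence classes are the left cells.

\begin{prop}\label{prop:mono}
If $z\le y$, then $\ba(z)\ge\ba(y)$, with equality if and only if $d_z=d_y$. The left cells are the fibres of $y\mapsto d_y$, and $d_y$ lies in the left cell of $y$.
\end{prop}
\begin{proof}
The morphism $y\,\coev=y\iota_y\circ y\epsilon_{d_y}$ has a left inverse, so $y$ splits $\epsilon_{d_y}$. In particular $y\le d_y$. We also have $d_y\le y$ by the definition of $d_y$.

If $z\le y$, then $z\epsilon_{d_y}$ is a direct summand of $xy\epsilon_{d_y}$ for some $x$. So it has a left inverse $r$, and
\[
\iota_z\circ\epsilon_{d_z}=\coev=z^\sharp r\circ z^\sharp z\epsilon_{d_y}\circ\coev=z^\sharp r\circ(\coev\,d_y)\circ\epsilon_{d_y}.
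\]
Since $\iota_z$ has a left inverse, $\epsilon_{d_z}=g\circ\epsilon_{d_y}$ for a nonzero $g:d_y\to d_z$ of degree $\ba(z)-\ba(y)$. The first assertion now follows from \eqref{eq:positive}, and the second follows from the first.
\end{proof}

\subsection{Bubbles on a left cell}
Every symmetric Cartan matrix is a principal submatrix of an invertible one, for example of $\left(\begin{smallmatrix}A&-N\\-N&2\end{smallmatrix}\right)$ with scalar blocks and $N$ large. By (U2) and Lemma \ref{lem:mixed}, the resulting embedding of $\dU1_\la$ preserves the canonical basis, the form and the structure constants. Hence it preserves $d_y$ and $\ba(y)-\nn(\la)$. So we assume, up to the end of Section \ref{sec:fock}, that $A$ is invertible.

Choose $\rho_i\in\Q$ with $\sum_i\rho_ia_{ij}=1$ for all $j$, and put $\omega=\sum_i\rho_ip_{i,1}$. By \eqref{eq:slide},
\begin{equation}\label{eq:omega}
\theta=\sP_b\,\omega-\omega\,\sP_b .
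\end{equation}
Fix $y\in1_\mu\dB1_\la$, and let $\Gamma$ be its left cell. Put $d=d_y$ and $D=\ba(y)-\nn(\mu)$. Note that $\cM_z=\cM_d$ for every $z\in\Gamma$.

\begin{lem}\label{lem:top}
If $f\in\End(y)$ is nonzero in $\cM_d$, then $y^\sharp f\circ\iota_y$ is a split monomorphism, and $\deg f\le2D$.
\end{lem}
\begin{proof}
By adjunction, $y^\sharp f\circ\iota_y\circ\epsilon_d$ is nonzero in $\cM_d$. Decompose $y^\sharp y$ into indecomposable objects. Then some component $g:d\to w$ of $y^\sharp f\circ\iota_y$, with $w\in\dB$, satisfies $g\circ\epsilon_d\ne0$ in $\cM_d$. By Lemma \ref{lem:split}, $d$ splits $g\circ\epsilon_d$. As in the proof of Proposition \ref{prop:mono}, this implies that $\epsilon_d$ factors through $g\circ\epsilon_d$.

By \eqref{eq:positive}, $g$ has degree zero and is an isomorphism. So $y^\sharp f\circ\iota_y$ is a split monomorphism. Its degree is $\deg f-D$, and this is at most $\deg m^d_{y^\sharp,y}=D$.
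\end{proof}

\begin{prop}\label{prop:omega}
We have the following.
\begin{enumerate}
\item $\deg m^z_{x,y}\le D$ for all $x\in\dB$ and $z\in\Gamma$.
\item The endomorphism $\omega^Dy$ is nonzero in $\cM_d$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $x=b^-1_\mu$ and $z\in\Gamma$, and suppose that $m^z_{x,y}$ is nonzero of degree $k$. Substitute \eqref{eq:omega} into the identity of Proposition \ref{prop:HL}. A term with a positive power of $\omega$ on the far left is that power times an endomorphism of $z$ of negative degree, so it vanishes. Hence $h\circ(x\omega^ky)\circ g=\id_z$. Thus $\omega^ky\ne0$ in $\cM_d$, and $k\le D$ by Lemma \ref{lem:top}.

Now let $k$ be the largest degree that occurs in this way. By Proposition \ref{prop:mono}, the elements $z$ with $\ba(z)>\ba(y)$ span a submodule of $\dU1_\la$. The quotient $M$ is bounded by \eqref{eq:defa}, and $\Gamma$ spans a submodule of $M$. Lemma \ref{lem:reduce}, applied to $q^ky\in M$, gives $\deg m^z_{x,y}\le k$ for all $x\in\dB$ and $z\in\Gamma$. Taking $x=y^\sharp$ and $z=d$, we get $k=D$. Both assertions follow.
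\end{proof}

\section{The lattice Fock space}\label{sec:fock}

\subsection{Vertex operators}
Let
\[
\FF=\bigoplus_{\la\in P}\C[\,p_{i,n}\mid i\in I,\ n\ge1\,]\,e^\la .
\]
We give $e^\la$ the energy $\nn(\la)$ and $p_{i,n}$ the energy $n$, and denote by $\FF_a$ the subspace of energy $a$. Let $e_i$ (upper signs) and $f_i$ (lower signs) act on $\phi\,e^\la$, for a polynomial $\phi$, by
\begin{equation}\label{eq:vertex}
c_{i,\la}\Res_z\ z^{\pm\la_i}\exp\Big(\pm\sum_{n\ge1}\frac{p_{i,n}}nz^n\Big)\,\phi\big(p_{j,n}\mp a_{ij}z^{-n}\big)\,e^{\la\pm\alpha_i},
\end{equation}
where $\Res_z$ is the coefficient of $z^{-1}$. These are the zero modes of the usual vertex operators, with $p_{i,n}=\alpha_i(-n)$, and they preserve the energy.

Put $\alpha_i(n)=n\sum_ja_{ij}\,\partial/\partial p_{j,n}$. The space $\FF$ has a symmetric form for which the $e^\la$ are orthonormal and $p_{i,n}$ is adjoint to $\alpha_i(n)$. Since $A$ is invertible, the form is nondegenerate on each subspace of fixed weight and energy. By \eqref{eq:vertex}, $e_i$ is adjoint to $f_i$.

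Identify $\FF$ with $\bigoplus_\la\Pi_\la$. As in \cite{BHLW}, an object $X\in1_\mu\cU1_\la$ acts on $\phi\in\Pi_\la$ by encircling it:
\begin{equation}\label{eq:encircle}
X\cdot\phi=\ev\circ(X\phi X^\sharp)\circ\coev\in\Pi_\mu .
\end{equation}
Since $\cU$ is pivotal, this operator depends only on the isomorphism class of $X$ up to shift, and it is additive and multiplicative in $X$. So we obtain an action of $\dU_\Z$ in which $q$ acts by $1$. For $X=E_i$ or $F_i$, move $\phi$ out of the circle by \eqref{eq:slide}, and evaluate the dotted circles by (U3). With $\mathsf y=z^{-1}$, the result is \eqref{eq:vertex}. Thus \eqref{eq:encircle} is the action by vertex operators.

\subsection{A formula for $\ba$}

\begin{thm}\label{thm:fock}
Let $\g$ be symmetric with invertible Cartan matrix, and let $y\in\dB$. Then $y$ acts by zero on $\FF_a$ for $a<\ba(y)$, and by an operator of rank one on $\FF_{\ba(y)}$. In particular, $\ba(y^\sharp)=\ba(y)$.
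\end{thm}
\begin{proof}
The operators $y$ and $y^\sharp$ are adjoint, so they have the same rank on each $\FF_a$. It therefore suffices to prove the two assertions on ranks for the operator $y^\sharp$. Let $\la$, $\mu$, $d$ and $D$ be as in Proposition \ref{prop:omega}. Write $\epsilon=\epsilon_d$, and let $\bar\epsilon$ span the lowest degree part of $\Hom(d,1_\la)$.

\emph{Step 1.} By Proposition \ref{prop:omega} and Lemma \ref{lem:top}, the morphism $y^\sharp\omega^Dy\circ\iota_y$ has a left inverse $\pi$, of degree $-D$. The morphism $\bar\epsilon\circ\pi$ is nonzero, and it has the same degree as $\ev$. By (U1) and \eqref{eq:positive}, the space $\Hom(y^\sharp y,1_\la)$ is one-dimensional in this degree. So after rescaling $\bar\epsilon$ we have $\ev=\bar\epsilon\circ\pi$. For $\phi\in\Pi_\mu$ of energy $a$, this gives
\[
y^\sharp\cdot\phi=\bar\epsilon\circ\chi(\phi)\circ\epsilon,\qquad
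\chi(\phi)=\pi\circ(y^\sharp\phi y)\circ\iota_y\in\End(d).
\]
The degree of $\chi(\phi)$ is $2(a-\ba(y))$. Hence $\chi(\phi)$ is zero if $a<\ba(y)$, and it is a scalar if $a=\ba(y)$. Moreover $\chi(\omega^D)=1$. So $y^\sharp$ kills $\FF_a$ for $a<\ba(y)$, and maps $\FF_{\ba(y)}$ onto $\C\,\bar\epsilon\circ\epsilon$.

\emph{Step 2.} It remains to prove that $\bar\epsilon\circ\epsilon\ne0$. By Lemma \ref{lem:detect}, choose $\tilde\g$ and $v$ with $dv\ne0$ in $\tilde\cM_{\tilde\la}$. Then $\epsilon v\ne0$ in this category, because $d\epsilon v$ has a left inverse. By \eqref{eq:tensorC}, $\epsilon v$ spans the lowest degree part of $\Hom(v,dv)$.

By adjunction, $g_0=(v^\sharp\epsilon v)\circ\coev$ spans the lowest degree part of $\Hom(1_{\tilde\la},v^\sharp dv)$, both in $\tilde\cU$ and in $\tilde\cM_{\tilde\la}$. Let $-k$ be its degree. By Lemma \ref{lem:split}, the multiplicity of $1_{\tilde\la}$ in the product $v^\sharp\cdot dv$ has degree $k$. In $\tilde\cU$, the morphism $h_0=\ev\circ(v^\sharp\bar\epsilon v)$ likewise spans the part of degree $-k$ of $\Hom(v^\sharp dv,1_{\tilde\la})$.

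Now $v^\sharp=\prod_jF_j1_\la$ and $dv$ are canonical basis elements for $\tilde\g$. So Proposition \ref{prop:HL} applies to their product, and the morphisms $g$ and $h$ which it provides are multiples of $g_0$ and $h_0$. Therefore
\[
0\ne h_0\circ(\theta^kdv)\circ g_0=\ev\circ\big(\theta^k(\bar\epsilon\circ\epsilon)v\big)\circ\coev,
\]
and $\bar\epsilon\circ\epsilon\ne0$.
\end{proof}

\section{Folding}\label{sec:fold}

\subsection{Comparison with a symmetric type}
Now let $\g$ be symmetrizable. By \cite[12.1.1, 14.1.2]{L93}, there are a symmetric $\hat\g$ and an automorphism $\sigma$ of its oriented graph with the following properties. The set $I$ is the set of $\sigma$-orbits of vertices, no edge joins two vertices of one orbit, and $\alpha_i\mapsto\sum_{j\in i}\alpha_j$ is an isometry.

We treat one coset $\la_0+Q$ at a time. Choose $\hat\la_0$ with $\langle h_j,\hat\la_0\rangle=\langle h_i,\la_0\rangle$ for $j\in i$, and let $\sigma$ act on $\hat\la_0+\hat Q$ fixing $\hat\la_0$. We identify $\la_0+Q$ with the set of fixed weights. The two functions $\nn$ differ on it by a constant. Adding a constant to $\nn$ only adds the same constant to $\Delta$ and $\ba$, so we may assume that they agree. If we take $c_{j,\hat\la_0}=1$, then $\sigma$ acts on the $2$-category $\hat\cU$ of this coset by relabelling strands. Let $\hat B$ be the corresponding canonical basis.

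\begin{prop}\label{prop:fold}
There is an injective map $x\mapsto\hat x$ from $1_\mu\dB1_\la$ to $1_\mu\hat B1_\la$, sending $1_\la$ to $1_\la$, such that
\[
\deg m^z_{x,y}\le\deg m^{\hat z}_{\hat x,\hat y},\qquad \val(x,y)\ge\val(\hat x,\hat y).
\]
\end{prop}
\begin{proof}
\emph{Step 1.} Let $s$ be the order of $\sigma$, and let $\mathcal O\subset\C$ be the ring generated by the $s$-th roots of unity. An \emph{equivariant object} is an object $X$ between fixed weights, together with an isomorphism $\varphi:\sigma X\to X$ of degree zero whose $s$-fold iterate is the identity. Each $z\in\hat B^\sigma$ has such a structure, and we choose one.

Let $K$ be the Grothendieck ring of equivariant objects in the sense of \cite[11.1.5]{L93}. It is free over $\mathcal O[q^{\pm1}]$ with basis $\hat B^\sigma$. The coefficient of $z$ in $(X,\varphi)$ is the graded trace of $\varphi$ on the multiplicity space of $z$ in $X$. So each structure constant of $K$ has degree at most that of the corresponding structure constant of $\hat B$.

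\emph{Step 2.} Put $\mathbf E_i=\prod_{j\in i}E_j$ and $\mathbf F_i=\prod_{j\in i}F_j$, with $\varphi$ given by permuting the strands. Strands with different colours in one orbit pass freely through each other. For $i\ne i'$, crossings give an equivariant isomorphism $\mathbf E_i\mathbf F_{i'}\cong\mathbf F_{i'}\mathbf E_i$. For $\la_i\ge0$ we have
\[
\mathbf E_i\mathbf F_i1_\la\cong\prod_{j\in i}\big(F_jE_j\oplus[\la_i]\,1\big)1_\la .
\]
The summands which are fixed by $\sigma$ contribute $\mathbf F_i\mathbf E_i1_\la+[\la_i]_i1_\la$ to the class in $K$, and the others contribute zero. The case $\la_i\le0$ is the same.

So we obtain a homomorphism $\Phi:\dU'\to K\otimes\Q(q)$, where $\dU'$ is defined like $\dU$ but without the Serre relations. The trace of a cyclic permutation of tensor factors gives $\mathbf F_i^n=[n]_i!\prod_{j\in i}F_j^{(n)}$, and similarly for $\mathbf E_i$. Hence $\Phi$ maps divided powers into $K$.

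\emph{Step 3.} Consider the duality of $\hat\cU$ which reflects diagrams in a horizontal line, reverses their orientation, and conjugates scalars. It commutes with $\sigma$ and lifts the bar involution. So it induces an $\mathcal O$-linear ring involution $X\mapsto\overline X$ of $K$, which inverts $q$, fixes $\mathbf E_i$ and $\mathbf F_i$, and sends each $z\in\hat B^\sigma$ to a scalar multiple of itself.

We claim that $\overline z=z$. This holds whenever $z$ occurs with multiplicity $1$ in a product of two elements of $\hat B^\sigma$ for which it is known. Let $b\neq1$ be a $\sigma$-fixed canonical basis element of the negative half. Choose $i$ with $n=\varepsilon_j(b)>0$ for $j\in i$. Then $b'=\prod_{j\in i}\tilde e_j^nb$ is fixed, and $b$ occurs with multiplicity $1$ in $\prod_{j\in i}f_j^{(n)}b'$ by \eqref{eq:string}. So the claim holds for $b^-1_\la$ by induction, and likewise for $b^+1_\la$. If $z=b\diamond_\la b'$ is fixed, then so are $b$ and $b'$, and the claim follows for $z$.

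\emph{Step 4.} Let $(X,Y)_K$ be the graded trace of $\sigma$ on $\Hom(\overline X,Y)\otimes_{\Pi_\la}\C$. This form is bilinear in $q$ and sesquilinear over $\mathcal O$. For $z,z'\in\hat B^\sigma$, we have $(z,z')_K\in\delta_{zz'}+q\mathcal O[[q]]$ and $\val(z,z')_K\ge\val(z,z')$. In particular, $(X,X)_K=0$ only for $X=0$.

The adjunctions between $\mathbf E_i$ and $\mathbf F_i$ are equivariant, so the pullback of the form to $\dU'$ satisfies \eqref{eq:adj}. Consider two words in the $\mathbf F_i$, the first being $\mathbf F_{i_1}\cdots\mathbf F_{i_l}$. Modulo diagrams with fewer crossings of equally coloured strands, $\sigma$ permutes the basis of (U2) for the morphisms between them. A basis diagram is fixed exactly when the strands of each letter stay together and carry equally many dots. So the trace equals
\[
\prod_{k=1}^l(1-q_{i_k}^2)^{-1}\sum_w\ \prod_{k<k',\ w(k)>w(k')}q^{-(\alpha_{i_k},\alpha_{i_{k'}})},
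\]
where $w$ runs over the permutations carrying the first word to the second. This is Lusztig's form on $\mathbf f$.

These values and \eqref{eq:adj} determine a form on $\dU'$. So the pullback of $(\ ,\ )_K$ agrees with the pullback of the form on $\dU$. Since $(\ ,\ )_K$ has no nonzero isotropic vector, $\Phi$ factors through an isometric homomorphism $\dU_\Z\to K$. It commutes with the bar involutions.

\emph{Step 5.} For $x\in\dB$, write $\Phi(x)=\sum_zc_zz$. The $c_z$ are bar-invariant, and $(x,x)\in1+q\Z[[q]]$. Hence the $c_z$ lie in $\mathcal O$, and $\sum_z|c_z|^2=1$. This equation also holds for all Galois conjugates, and a nonzero algebraic integer has norm at least $1$ in absolute value. So exactly one $c_z$ is nonzero, and we let $\hat x$ be the corresponding $z$. The map $x\mapsto\hat x$ is injective by almost orthonormality. The two inequalities follow from Steps 1 and 4.
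\end{proof}

\subsection{The function $\ba$ in general}

\begin{prop}\label{prop:general}
Let $\g$ be symmetrizable, and let $y\in1_\mu\dB1_\la$.
\begin{enumerate}
\item There is a unique $d=d_y\in1_\la\dB1_\la$ with $\nn(\mu)+\deg m^d_{y^\sharp,y}=\Delta(d)$. We have $d^\sharp=d=d_d$, and the number $\ba(y):=\Delta(d)$ equals $\ba(\hat y)$.
\item The lowest coefficient $\varsigma_d$ of $(1_\la,d)$ is $\pm1$, and
\[
\varsigma_d\,m^d_{x^\sharp,y}\in q^{\nn(\mu)-\ba(y)}(\delta_{xy}+q\Z[q])\qquad(x\in1_\mu\dB1_\la).
\]
\item If $m^z_{x,y}\ne0$, then $\ba(z)\ge\ba(y)$. In the case of equality, we have $d_z=d_y$ and $\deg m^z_{x,y}\le\ba(y)-\nn(\mu)$.
\end{enumerate}
\end{prop}
\begin{proof}
By Proposition \ref{prop:fold} and Lemma \ref{lem:d},
\[
\nn(\mu)+\deg m^w_{x^\sharp,y}\ \le\ \nn(\mu)+\deg m^{\hat w}_{\widehat{x^\sharp},\hat y}\ \le\ \Delta(\hat w)\ \le\ \Delta(w).
\]
The middle inequality is strict unless $\widehat{x^\sharp}=\hat y^\sharp$ and $\hat w=d_{\hat y}$. For $x=y$, the left-hand side of \eqref{eq:expand} has constant term $1$. So all three inequalities are equalities for some $w=d$. This element is unique, and we get $\hat d=d_{\hat y}$ and $\widehat{y^\sharp}=\hat y^\sharp$.

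The lowest coefficients of $m^d_{y^\sharp,y}$ and $(1_\la,d)$ are integers with product $1$. For $x\ne y$ the middle inequality is strict. This proves (1) and (2), where $d_d=d$ comes from Proposition \ref{prop:mono}. Part (3) follows from Propositions \ref{prop:fold}, \ref{prop:mono} and \ref{prop:omega}(1).
\end{proof}

\section{Extremal weight modules and tensor products}\label{sec:main}

\subsection{The filtration}
Let $\g$ be symmetrizable. Let $\mathcal D$ be the set of all the elements $d_y$, and put $\Gamma_d=\{\,y\in\dB\mid d_y=d\,\}$ for $d\in\mathcal D$. If $y\in1_\mu\dB1_\la$, then $\ba(y)\ge\nn(\mu)$. Also $\ba(y)-\nn(\la)$ is a nonnegative integer, which vanishes exactly when $d_y=1_\la$.

Let $d\in\mathcal D\cap\dB1_\la$. By Proposition \ref{prop:general}(3), the elements $z$ with $\ba(z)>\ba(d)$ span a submodule of $\dU1_\la$. The quotient is bounded, and $\Gamma_d$ spans a submodule of it, which we denote by $V_d$. Thus $V_d$ is an integrable module with global basis $\Gamma_d$. We put $V^{\min}(\la)=V_{1_\la}$.

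\begin{thm}\label{thm:filt}
We have the following.
\begin{enumerate}
\item The formula $\langle x,y\rangle=\varsigma_dm^d_{x^\sharp,y}$ defines a nondegenerate symmetric form on $V_d$, for which every $u\in\dU$ is adjoint to $u^\sharp$. For $x,y\in\Gamma_d$ of weight $\mu$,
\[
\langle x,y\rangle\in q^{\nn(\mu)-\ba(d)}(\delta_{xy}+q\Z[q]).
\]
\item Let $M$ be a nonzero based quotient of $\dU1_\la$, for example $V(\la)$, or $V(\xi)\otimes V(-\zeta)$ with $\xi-\zeta=\la$. Let $M^k$ be the span of the elements $x\in B(M)$ with $\ba(x)\ge\nn(\la)+k$. Then the $M^k$ are submodules with $M^0=M$ and $\bigcap_kM^k=0$, and
\[
M^k/M^{k+1}\cong\bigoplus_{\substack{d\in\mathcal D\cap B(M)\\ \ba(d)=\nn(\la)+k}}V_d .
\]
In particular, $M/M^1\cong V^{\min}(\la)$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) On $\dU1_\la$, consider the form given by the coefficient of $d$ in $x^\sharp y$. It is symmetric because $d^\sharp=d$, and it makes $u$ adjoint to $u^\sharp$. By Proposition \ref{prop:general}(3), its radical contains every $y$ with $\ba(y)>\ba(d)$. So it induces a form on $V_d$. The estimate is Proposition \ref{prop:general}(2), and it implies nondegeneracy.

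(2) By Proposition \ref{prop:general}(3), it is enough to show that each $\Gamma_d$ is contained in $B(M)$ or disjoint from it. Let $y\in\Gamma_d$ have weight $\mu$. Since $d$ occurs in $y^\sharp y$, we only need to see that $y$ occurs in $yd$.

Put $D=\ba(d)-\nn(\mu)$ and $D'=\ba(d)-\nn(\la)$. By Proposition \ref{prop:general}(3), the vectors $q^{D'}yd$ and $q^Dy^\sharp y$ of $V_d$ lie in the $A_0$-span of $\Gamma_d$. The coefficient of $d$ in the second one is a unit. By (1), $\langle yd,y\rangle=\langle d,y^\sharp y\rangle$ has order exactly $-D-D'$. By (1) again, the coefficient of $y$ in $q^{D'}yd$ is a unit.
\end{proof}

\begin{rem}
By Theorem \ref{thm:fock} and the proof of Proposition \ref{prop:general}, we have $\ba(x^\sharp)=\ba(x)$. So $\ba$ is constant on two-sided cells. By Proposition \ref{prop:general}(3) and the last proof, $\ba(x)-\nn(\la)$ for $x\in\dB1_\la$ is the largest degree of $m^z_{x,y}$ with $y$ and $z$ in the two-sided cell of $x$. This is the $a$-function of \cite{L95}, so Theorem \ref{thm:fock} is an explicit formula for it.
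\end{rem}

\subsection{Kashiwara's conjecture}

\begin{thm}\label{thm:main}
Let $\g$ be a symmetrizable Kac--Moody algebra, and let $\la\in P$.
\begin{enumerate}
\item The radical of Kashiwara's form on $V(\la)$ is spanned by the global basis elements $x$ with $\ba(x)>\nn(\la)$.
\item The quotient by the radical is $V^{\min}(\la)$. It satisfies {\rm(K1)--(K3)}, and each of its weights $\mu$ satisfies $(\mu,\mu)\le(\la,\la)$.
\item If $\g$ is symmetric and $x\in\dB1_\la$, then $xu_\la$ lies in the radical if and only if $xe^\la=0$ for the action \eqref{eq:vertex}.
\end{enumerate}
\end{thm}
\begin{proof}
Pull back the form of Theorem \ref{thm:filt}(1) along $V(\la)\to V^{\min}(\la)$. The result satisfies $\langle u_\la,x\rangle=m^{1_\la}_{1_\la,x}=\delta_{x,1_\la}$ and has the required adjointness. So it is Kashiwara's form. Now (1), (K1) and (K2) follow from Theorem \ref{thm:filt}. In weight $\la$, the value $\langle x,y\rangle$ lies in $\delta_{xy}+q\Z[q]$ and is bar-invariant, which gives (K3). The bound on weights is the inequality $\ba(x)\ge\nn(\mu)$.

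The vectors of weight $\la$ in $\FF$ have energy at least $\nn(\la)$, and those of energy $\nn(\la)$ are the multiples of $e^\la$. So (3) follows from (1) and Theorem \ref{thm:fock} when $A$ is invertible. Adding vertices changes neither $\ba(x)-\nn(\la)$ nor the polynomial $xe^\la$, so (3) holds in general.
\end{proof}

\begin{thm}\label{thm:fail}
Let $\g$ be of indefinite type. There is a weight $\la$ such that Kashiwara's form on $V(\la)$ is degenerate. Hence both {\rm(K1)} and {\rm(K2)} fail for $V(\la)$.
\end{thm}
\begin{proof}
Write $I=\{1,\dots,r\}$. By \cite[Theorem 4.3]{Kac}, there is $\beta=\sum_ik_i\alpha_i$ with all $k_i\in\Z_{>0}$ and $\nn(\beta)<0$. Choose $\nu\in P$ with $\nu_i=k_i+\sum_{j<i}a_{ij}k_j$ for all $i$, and put $u=f_r^{(k_r)}\cdots f_1^{(k_1)}$. Then $uu_\nu=S_r\cdots S_1u_\nu$ is nonzero. Its weight $\nu-\beta$ lies in $W\nu$, so $(\nu,\beta)=\nn(\beta)$.

The vector $u_\nu\otimes u_\nu\in V(\nu)\otimes V(\nu)$ is extremal, with $S_w(u_\nu\otimes u_\nu)=S_wu_\nu\otimes S_wu_\nu$. The component of $u(u_\nu\otimes u_\nu)$ in $V(\nu)_{\nu-\beta}\otimes V(\nu)_\nu$ is a nonzero multiple of $uu_\nu\otimes u_\nu$. Hence $uu_\la\ne0$ in $V(\la)$ for $\la=2\nu$. But
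\[
\nn(\la-\beta)-\nn(\la)=-2(\nu,\beta)+\nn(\beta)=-\nn(\beta)>0,
\]
so $uu_\la$ lies in the radical by Theorem \ref{thm:main}(2). Finally, (K2) would imply (K1).
\end{proof}

\begin{ex}
Let $I=\{1,2\}$ and $a_{12}=a_{21}=-r$ with $r\ge1$. Let $s_{i,k}$ be the coefficient of $z^k$ in $\exp(-\sum_np_{i,n}z^n/n)$. For the canonical basis element $f_2f_11_\la$, formula \eqref{eq:vertex} gives
\[
f_2f_1e^\la=\pm\sum_{k\ge0}\binom{k+r-1}{r-1}s_{1,\la_1-1-k}\,s_{2,\la_2+r-1+k}\,e^{\la-\alpha_1-\alpha_2}.
\]
So $f_2f_1u_\la$ lies outside the radical exactly when $\la_1\ge1$ and $\la_1+\la_2\ge2-r$. For $r=3$ and $\la=2\Lambda_1-4\Lambda_2$, it lies in the radical, and it is nonzero by the last proof with $\beta=\alpha_1+\alpha_2$.
\end{ex}

\begin{rem}
In finite and affine type, every $V_d$ has a weight $\mu$ with $\nn(\mu)=\ba(d)$ \cite{L95,BN}. We do not know whether this is true in indefinite type, and we do not have a closed character formula for $V^{\min}(\la)$.
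\end{rem}

\section*{List of Notations}
\noindent\begin{tabular}{ll}
$\nn(\la)$ &: $(\la,\la)/2$\\
$\dB$, $m^z_{x,y}$, $\sharp$, $\Delta$ &: the canonical basis of $\dU$ and its associated data (Section \ref{sec:pre})\\
$\cU$, $\Pi_\la$, $\sP_b$, $\theta$ &: the Kac--Moody $2$-category and its associated data (Section \ref{sec:pre})\\
$\cM_z$, $\cM_\la$ &: the simple quotients of $\cU1_\la$ (Section \ref{sec:simple})\\
$d_y$, $\epsilon_d$, $\ba$ &: distinguished elements, their morphisms, and the function $\ba$ (Section \ref{sec:a})\\
$\FF$, $\FF_a$ &: the lattice Fock space and its energy spaces (Section \ref{sec:fock})\\
$V_d$, $V^{\min}(\la)$ &: the summands of the layers of the filtration (Section \ref{sec:main})
\end{tabular}

\begin{thebibliography}{99}
\bibitem{BN} J. Beck, H. Nakajima, \emph{Crystal bases and two-sided cells of quantum affine algebras}, Duke Math. J. 123 (2004), 335--402.
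\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem{BHLW} A. Beliakova, K. Habiro, A. Lauda, B. Webster, \emph{Cyclicity for categorified quantum groups}, J. Algebra 452 (2016), 118--132.
\bibitem{Bo} R. Borcherds, \emph{Vertex algebras, Kac--Moody algebras, and the Monster}, Proc. Natl. Acad. Sci. USA 83 (1986), 3068--3071.
\bibitem{EW} B. Elias, G. Williamson, \emph{Relative hard Lefschetz for Soergel bimodules}, J. Eur. Math. Soc. 23 (2021), 2549--2581.
\bibitem{FH1} J. Fang, X. He, \emph{Thickening realization and positivity properties of canonical bases}, arXiv:2609.06676.
\bibitem{FH2} J. Fang, X. He, \emph{Multiplication from comultiplication in modified quantum groups}, arXiv:2611.41487.
\bibitem{FK} I. Frenkel, V. Kac, \emph{Basic representations of affine Lie algebras and dual resonance models}, Invent. Math. 62 (1980), 23--66.
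\bibitem{H} R. Hiasa, \emph{Polyhedral realization of the crystal bases for extremal weight modules over quantized hyperbolic Kac--Moody algebras of rank 2}, arXiv:2112.02493.
\bibitem{J} A. Joseph, \emph{Goldie rank in the enveloping algebra of a semisimple Lie algebra I, II}, J. Algebra 65 (1980), 269--306.
\bibitem{Kac} V. Kac, \emph{Infinite-dimensional Lie algebras}, third edition, Cambridge University Press, 1990.
\bibitem{K93} M. Kashiwara, \emph{Global crystal bases of quantum groups}, Duke Math. J. 69 (1993), 455--485.
\bibitem{K94} M. Kashiwara, \emph{Crystal bases of modified quantized enveloping algebra}, Duke Math. J. 73 (1994), 383--413.
\bibitem{K02} M. Kashiwara, \emph{On level-zero representations of quantized affine algebras}, Duke Math. J. 112 (2002), 117--175.
\bibitem{K05} M. Kashiwara, \emph{Level zero fundamental representations over quantized affine algebras and Demazure modules}, Publ. Res. Inst. Math. Sci. 41 (2005), 223--250; arXiv:math/0309142.
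\bibitem{KhL1} M. Khovanov, A. Lauda, \emph{A diagrammatic approach to categorification of quantum groups I}, Represent. Theory 13 (2009), 309--347.
\bibitem{KhL3} M. Khovanov, A. Lauda, \emph{A diagrammatic approach to categorification of quantum groups III}, arXiv:0807.3250.
\bibitem{KwL} J.-H. Kwon, S.-H. Lee, \emph{Infinite-level Fock spaces, crystal bases, and tensor product of extremal weight modules of type $A_{+\infty}$}, arXiv preprint, 2025.
\bibitem{Lee} S.-H. Lee, \emph{The crystal of the categorified quantum group}, arXiv:2609.30073.
\bibitem{L87} G. Lusztig, \emph{Cells in affine Weyl groups II}, J. Algebra 109 (1987), 536--548.
\bibitem{L93} G. Lusztig, \emph{Introduction to quantum groups}, Progr. Math. 110, Birkh\"auser, 1993.
\bibitem{L95} G. Lusztig, \emph{Quantum groups at $v=\infty$}, Progr. Math. 131, Birkh\"auser, 1995, 199--221.
\bibitem{MM} V. Mazorchuk, V. Miemietz, \emph{Cell 2-representations of finitary 2-categories}, Compos. Math. 147 (2011), 1519--1545.
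\bibitem{Mc} P. McNamara, \emph{Folding KLR algebras}, arXiv:1603.05768.
\bibitem{N} H. Nakajima, \emph{Extremal weight modules of quantum affine algebras}, arXiv:math/0204183.
\bibitem{R} R. Rouquier, \emph{Quiver Hecke algebras and 2-Lie algebras}, Algebra Colloq. 19 (2012), 359--410.
\bibitem{SY} D. Sagaki, D. Yu, \emph{Path model for an extremal weight module over the quantized hyperbolic Kac--Moody algebra of rank 2}, arXiv:1712.01009.
\bibitem{VV} M. Varagnolo, E. Vasserot, \emph{Canonical bases and KLR-algebras}, J. Reine Angew. Math. 659 (2011), 67--100.
\bibitem{W15} B. Webster, \emph{Canonical bases and higher representation theory}, Compos. Math. 151 (2015), 121--166.
\bibitem{W16} B. Webster, \emph{Unfurling Khovanov--Lauda--Rouquier algebras}, arXiv:1603.06311.
\end{thebibliography}
\end{document}
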